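\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,latexsym,a4}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{defi}[teo]{Definition}
\newtheorem{conj}[teo]{Conjecture}
\newtheorem{exa}[teo]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\Vol}{{\rm Vol}}
\newcommand{\Cl}{{\rm Cl}}
\newcommand{\Li}{{\rm Li}_2}
\newcommand{\Proof}{\noindent{\it Proof.} }
\newcommand{\cvd}{\hfill$\Box$\medskip}

\title{The Volume Conjecture For Quantum Hyperbolic Invariants\\
Of A Universal Class Of Links In Closed $3$-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We determine the asymptotic behaviour of the quantum hyperbolic invariants $H_N(W,L,\rho)$ for a class of hyperbolic links that we call {\it regular}. Every link in every closed oriented $3$-manifold $W$ is a sublink of a regular link to which the result applies for all flat $PSL(2,\C)$-bundles $\rho$ at once. The growth rate is $\Vol(W\setminus L)/2\pi$ if and only if $w_2(\rho)$ is dual to the mod $2$ cubic form of $W$. In that case, up to exponentially small errors, the bundle enters only through the factor $\exp({\rm R}(W,\rho)/2\pi iN)$, where ${\rm R}(W,\rho)$ is its complex volume. Hence these invariants recover the volume of every closed hyperbolic $3$-manifold, possibly after passing to a finite cover. The case of arbitrary hyperbolic links remains open.
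\end{abstract}

\section{Introduction}

In \cite{K1} Kashaev used the cyclic quantum dilogarithm to write down state sums for links $L$ in closed oriented $3$-manifolds $W$. For $W=S^3$ they are special values of the coloured Jones polynomials \cite{K2,MM,BB4}, and his Volume Conjecture \cite{K3} predicts that for a hyperbolic link they grow like $\exp(N\Vol(S^3\setminus L)/2\pi)$. Baseilhac and Benedetti \cite{BB1} proved invariance for every $W$, within the larger family of {\it quantum hyperbolic invariants} (QHI) $H_N(W,L,\rho)$. Here $N>1$ is odd and $\rho$ is a flat $PSL(2,\C)$-bundle over $W$. The QHI are defined up to $2N$-th roots of unity, so $K_N=H_N^{2N}$ is a complex number.

A triple $(W,L,\rho)$ carries two hyperbolic geometries. One is that of $W\setminus L$. The other is that of $\rho$, measured by
$${\rm R}(W,\rho)={\rm CS}(\rho)+i\,\Vol(\rho)\quad{\rm mod}\ \pi^2\Z .$$
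Section 5 of \cite{BB1} proposes a Volume Conjecture for the QHI, and leaves open how the two geometries share the asymptotics.

Little has been proved since. Numerical computations in \cite{BB5} showed parity effects. Recently Baseilhac and Ben Aribi \cite{BBA} treated the figure-eight knot complement: the growth rate of its QHI does not depend on the holonomy, and equals $\Vol/2\pi$ or $0$ according to a parity. Similar phenomena occur for the related invariants of surface diffeomorphisms \cite{BWY,GY}. For the Jones and Turaev-Viro invariants, volume conjectures are known on universal families of links with octahedral complements \cite{Co,V,BDKY}, but no flat bundle is present there. We know of no earlier result in which ${\rm R}(W,\rho)$ is extracted from the asymptotics of the QHI.

The present paper answers the question for the {\it regular} links, whose complements are tiled by regular ideal tetrahedra and octahedra. Every link in every $W$ is contained in a regular link $L$ for which all bundles are admissible (see Def.~\ref{regular}). For such a link, the QHI grow at the rate $\Vol(W\setminus L)/2\pi$ exactly when
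\begin{equation}\label{cond}
w_2(\rho)\cup h=h^3\qquad\hbox{for all }h\in H^1(W;\Z/2),
\end{equation}
and then, for some $\sigma>0$ and up to $2N$-th roots of unity,
\begin{equation}\label{main}
H_N(W,L,\rho)=Z_N(W,L)\ \exp\Big(\frac{{\rm R}(W,\rho)}{2\pi iN}\Big)\ \big(1+O(e^{-\sigma N})\big).
\end{equation}
So the link governs the exponential growth, and the bundle appears at order $1/N$. If the cubic form of $W$ vanishes, $\rho$ lifts to $SL(2,\C)$ and $\rho_0$ is the trivial bundle, we obtain
\begin{equation}\label{ratio}
\lim_{N\to\infty}\frac{K_N(W,L,\rho)}{K_N(W,L,\rho_0)}=\pm\exp\Big(\frac{{\rm R}(W,\rho)}{i\pi}\Big).
\end{equation}
The right side is the classical dilogarithmic invariant of \cite{BB2}, whose formal analogy with the QHI was a main motivation for the conjectures of \cite{BB1}. Formula (\ref{main}) has the shape suggested by the refined quantum modularity conjecture of Garoufalidis and Zagier \cite{GZ}.

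\medskip

\noindent{\bf Description of the paper.} In Section \ref{TRI} we attach to a branched triangulation a Lagrangian lattice, in the spirit of Neumann \cite{N1}, and find in it the origin of (\ref{cond}). We then complete an ideal triangulation of $W\setminus L$ to a distinguished triangulation of $(W,L)$ by adding thin tetrahedra.

In Section \ref{SUMS} we let the thin tetrahedra collapse, an idea used in \cite{BB3,AK1}. The QHI become sums over a lattice, comparable to the formulas of \cite{AK2,GY}.

In Subsection \ref{STAT} we state the two main results, which are proved in Subsections \ref{EXIST} and \ref{ASYM}. The key point is that, once the factor $\exp({\rm R}(W,\rho)/2\pi iN)$ is removed, changing $\rho$ only translates the summation lattice. The dominant Fourier mode does not see this translation. Subsection \ref{COMP} contains the consequences, and Section \ref{CONJ} says what remains open. The analytic facts are collected in the Appendix.

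We use the terminology of \cite{BB1}, quoted with the numbering of its arXiv version. The manifold $W$ is always closed, connected and oriented.

\section{Distinguished triangulations for regular links}\label{TRI}

\subsection{Generalities on branched triangulations}

Let $T$ be a possibly singular triangulation of $W$ with a branching, and let $E$ be its set of edges. Each tetrahedron $\Delta$ has vertices $0,1,2,3$, opposite faces $F_0,\dots,F_3$, and a sign $*=*_\Delta$. For a function $\lambda$ on $E$ put
$$s_\Delta(\lambda)=\lambda_{03}+\lambda_{12}-\lambda_{02}-\lambda_{13},\qquad t_\Delta(\lambda)=\lambda_{02}+\lambda_{13}-\lambda_{01}-\lambda_{23},$$
and $\ell(\lambda)=(s(\lambda),t(\lambda))$. Let $V$ be the group of pairs $\nu=(a,b)$ of integer valued functions on the set of tetrahedra. Set
$$\langle a,b\rangle=\sum_\Delta *\,a_\Delta b_\Delta,\qquad \Omega(\nu,\nu')=\langle a,b'\rangle-\langle a',b\rangle,$$
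$$\Lambda=\ell(\Z^E),\qquad\bar\Lambda=V\cap(\Lambda\otimes\Q).$$
Functions on the abstract edges will take the same value on opposite edges. We write $d_0,d_1,d_2$ for the values of such a function $d$ on $01$, $12$, $02$. If $d_0+d_1+d_2=0$ in every tetrahedron, then
\begin{equation}\label{pairing}
\Omega\big((*d_0,*d_1),\ell(\lambda)\big)=-\sum_{e\ {\rm abstract}}d(e)\lambda(e).
\end{equation}

A {\it flow} is a function $x$ on the faces such that $x_1=x_0+x_2$ in each tetrahedron, where $x_i=x(F_i)$. Put $k(x)=x_2-x_3$. Let $x^\lambda$ be the function with value $\lambda_{il}-\lambda_{jl}$ on the face $[i,j,l]$, $i<j<l$. It is a flow, and $k(x^\lambda)=s(\lambda)$.

\begin{lem}\label{flow}
For every flow $x$ we have
$$\langle x_0,s(\lambda)\rangle+\langle x^\lambda_0,k(x)\rangle=\langle t(\lambda),k(x)\rangle .$$
In particular $\Lambda$ is isotropic, and $\langle s(\lambda),t(\lambda)\rangle=2\langle x_0^\lambda,s(\lambda)\rangle$.
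\end{lem}

\Proof Let $y$ take the value $\lambda_{ij}-\lambda_{il}$ on $[i,j,l]$. On each tetrahedron one checks that
$$x_0s+x_0^\lambda k-tk=x_0y_0-x_1y_1+x_2y_2-x_3y_3 .$$
Multiply by $*$ and sum. The right sides cancel because $\sum *\Delta$ is a cycle. For $x=x^{\lambda'}$ the left side of the statement is symmetric in $\lambda,\lambda'$, which gives the last two claims. \cvd

\begin{lem}\label{lagr}
The lattice $\bar\Lambda$ is Lagrangian. It is generated by $\Lambda$ and the vectors $\ell(h)/2$, where $h\in\{0,1\}^E$ is a cocycle mod $2$.
\end{lem}

\Proof Let $\lambda$ take values in $\Q$ or $\Q/\Z$, with $\ell(\lambda)=0$. The quantity $\lambda_{ij}+\lambda_{il}-\lambda_{jl}$ is then the same for the three faces of a tetrahedron through the vertex $i$. Vertex links being connected, it depends only on the vertex; write it $2\mu_i$. The function $\mu_i+\mu_j$ lies in the kernel of $\ell$. Subtracting it from $\lambda$ leaves a cocycle $\lambda'$ with $2\lambda'=0$.

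Over $\Q$ this shows that the kernel of $\ell$ has dimension the number of vertices. Since $\chi(W)=0$, the rank of $\Lambda$ is the number of tetrahedra. Over $\Q/\Z$ it gives the generators of $\bar\Lambda$. \cvd

Given a $2$-cocycle $\varphi$ mod $2$, let $f=(f_0,f_1)\in V$ be such that
\begin{equation}\label{deff}
f_0=\varphi(F_2)+\varphi(F_3),\qquad f_1=\varphi(F_0)+\varphi(F_3)\qquad{\rm mod}\ 2 .
\end{equation}
For $\nu=(a,b)\in\bar\Lambda$ put $\varepsilon(\nu)=\langle a,b\rangle+\Omega(f,\nu)$ mod $2$. By isotropy $\varepsilon$ is a homomorphism.

\begin{lem}\label{cubic}
The homomorphism $\varepsilon$ vanishes on $\Lambda$, and $\varepsilon(\ell(h)/2)$ is the value of $h^3+\varphi\cup h$ on $[W]$.
\end{lem}

\Proof With $f_2=f_0+f_1$, the value of $f$ mod $2$ at an abstract edge is the sum of $\varphi$ over the two adjacent faces. So its sum around any edge is even, and the first claim follows from (\ref{pairing}) and Lemma \ref{flow}.

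On a tetrahedron, $h$ splits the vertices into two classes. The vector $(a,b)=\ell(h)/2$ equals $(0,1)$, $(-1,0)$, $(1,-1)$ for the splittings $01|23$, $03|12$, $02|13$ respectively, and vanishes for the other five. In all eight cases we have, mod $2$,
$$ab=h_{01}h_{12}h_{23},\qquad f_0b+f_1a=\varphi(F_3)h_{23}+\sum_{F=[i,j,l]}\varphi(F)h_{il}h_{jl}.$$
The last sum cancels between adjacent tetrahedra. The other terms compute the cup products. \cvd

\subsection{Regular links}

\begin{defi}\label{regular}{\rm
A link $L\subset W$ is {\it regular} if $M=W\setminus L$ is hyperbolic and has a branched ideal triangulation $T_0$ of the following kind. The manifold $M$ is tiled by regular ideal tetrahedra and octahedra. Each octahedron is cut into four tetrahedra around a diagonal, its {\it axis}, and in each of these four the axis is the edge $01$ or $23$.

A flat $PSL(2,\C)$-bundle $\rho$ on $W$ is {\it admissible} if, after lifting $T_0$ to the universal cover of $M$, there is a $\rho$-equivariant map from its vertices to $\C{\rm P}^1$ that separates the two ends of every edge.}
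\end{defi}

The dihedral angles $(\theta_0,\theta_1,\theta_2)$ of a tetrahedron of $T_0$ are $(\pi/3,\pi/3,\pi/3)$ or $(\pi/2,\pi/4,\pi/4)$. With $\Cl(\theta)=-\int_0^\theta\log|2\sin(u/2)|\,du$ we have $\Vol(M)=\sum_\Delta\Cl(\theta_0)$.

\subsection{Thin tetrahedra}\label{THIN}

Let $P$ be the standard spine dual to $T_0$. We call its regions {\it polygons}; their corners correspond to the abstract edges of $T_0$. The boundary tori of $M$ are tiled by two copies of each polygon.

On each torus draw two parallel meridians of $L$, which never leave a polygon by the side through which they entered, and whose projections to $P$ are in general position. Attach a disk to $P$ along each projection. As in \cite[\S 4.3]{BB1}, the result is dual to a distinguished triangulation $(T,H)$ of $(W,L)$, the edges of $H$ being dual to the disks. The curves cut the polygons along arcs, which may cross. The resulting {\it pieces} are dual to the edges of $T$ outside $H$.

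The tetrahedra of $T$ are those of $T_0$, called {\it thick}, and new ones, called {\it thin}. A thin tetrahedron is of one of two kinds:
\begin{itemize}
\item it is dual to a point where a curve crosses an edge of $P$, and has one edge in $H$;
\item it is dual to a double point of the curves, and has two opposite edges in $H$.
\end{itemize}
Orient $H$ along $L$, and orient the edge dual to each piece like the edge of $T_0$ dual to its polygon. This is a branching of $T$, in which the ends of an edge of $H$ are always consecutive.

For $\nu=(a,b)\in V$ and a thin $\Delta$, put $r_\Delta(\nu)=b_\Delta$ if the edge $12$ of $\Delta$ lies in $H$, and $r_\Delta(\nu)=a_\Delta$ otherwise.

\begin{lem}\label{jumps}
(i) The group $r(\Lambda)$ consists of the integer vectors $\varrho$ such that $\sum *\varrho_\Delta=0$ around each edge of $H$. In particular it is a direct summand.

\noindent (ii) The kernel of $r\circ\ell$ is generated by the indicator functions of the edges of $H$, those of the polygons, and one function for each curve $\mu$. The latter is the sum, over the arcs of $\mu$, of the indicator function of the part of the polygon on the left of the arc.
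\end{lem}

\Proof Let $[v,v']$ be an edge of $H$. A face $[v,v',x]$ is dual to a segment of the corresponding curve, and $j(x)=\lambda_{v'x}-\lambda_{vx}$ is the jump of $\lambda$ across that segment. If $(v,v',x,y)$ is an even permutation of the vertices of $\Delta$, then $r_\Delta(\ell(\lambda))=j(x)-j(y)$. So $*\,r_\Delta$ is the variation of the jump as the curve passes $\Delta$. This proves (ii) and the necessity in (i).

Conversely, given $\varrho$, choose integers on the segments of each curve with variations $*\varrho$. At a double point both strands use the same $\varrho_\Delta$. This is the condition for these integers to be, locally, the jumps of a function on the pieces. Polygons are disks, so such a function exists globally. \cvd

Let $V_0$ be the summand of $V$ given by the thick tetrahedra, and $\Lambda_0\subset V_0$ the projection of $\bar\Lambda\cap\ker r$.

\begin{lem}\label{red}
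We have $\bar\Lambda=\Lambda+(\bar\Lambda\cap\ker r)$, and $\Lambda_0$ is a primitive Lagrangian sublattice of $V_0$.
\end{lem}

\Proof Since $r(\Lambda)$ is a direct summand, it equals $r(\bar\Lambda)$. This is the first claim. The lattice $\Lambda_0$ is Lagrangian by symplectic reduction.

For primitivity, let $\nu\in\bar\Lambda\otimes\Q$ have $r(\nu)=0$ and integral thick part. Through $\Omega$, its thin part is a linear form in $r$, which is integral on the direct summand $r(\bar\Lambda)$. So we can make it integral by adding a thin vector in $\ker r$ orthogonal to $\bar\Lambda$. Such a vector lies in $\bar\Lambda\otimes\Q$. \cvd

Recall that an integral charge $c$ on $(T,H)$ has $c_0+c_1+c_2=1$, sum $2$ around the edges outside $H$, and sum $0$ around those of $H$. Charges exist, and adding $*\,\ell(\lambda)$ to $(c_0,c_1)$ gives another one \cite[\S 4.1]{BB1}. By Lemma \ref{jumps} we can fix a charge that {\it vanishes on the edges of $H$ in every thin tetrahedron}.

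\begin{lem}\label{angles}
The vector $(a^\circ,b^\circ)=\frac{*}{2\pi}(\theta_0-\pi c_0,\ \theta_1-\pi c_1)$ belongs to $\Lambda_0\otimes\R$.
\end{lem}

\Proof It is enough to prove that it is orthogonal to $\Lambda_0$. By (\ref{pairing}) we must show that $\sum(\theta-\pi c)(e)\lambda(e)=0$, the sum being over the thick corners, for each generator $\lambda$ of Lemma \ref{jumps} (ii). For the edges of $H$ this sum is empty.

Let $X$ be a polygon, or the part of a polygon on the left of an arc. Suppose it is cut by $p$ further arcs with $q$ crossings. Then it has $1+p+q$ pieces, each of total charge $2$. The two corners at an end of one of these arcs have total charge $1$, and the four corners at a crossing have total charge $2$. The other thin corners inside the sides of $X$ are opposite to an edge of $H$, and have charge $0$. Hence the corners of $X$ itself have total charge $2(1+p+q)-2p-2q=2$. For a polygon this matches the angle sum $2\pi$.

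Now let $\mu$ have $n$ arcs, and add up over their left parts. The corners at the ends of the arcs come in $n$ pairs $[v,x]$, $[v,y]$ belonging to a same thin tetrahedron, and each pair has charge $1$. So the thick corners on the left of $\mu$ have total charge $n$. Their total angle is $n\pi$, because an essential simple closed curve in a flat torus has total curvature zero. \cvd

\section{The QHI state sums as lattice sums}\label{SUMS}

Write $N=2m+1$ and $\zeta^x=\exp(2\pi ix/N)$ for $x\in\C$. The symbol $\equiv$ means equality up to a $2N$-th root of unity that does not depend on the summation indices. We call a sequence {\it moderate} if its modulus is $C_NN^D$, with $D$ constant and $C_N$ positive and periodic in $N$. For instance, the orders of the kernel and of the image mod $N$ of a fixed integer matrix are moderate.

\medskip

\noindent{\bf The state sums.} Let $g(u)=\prod_{j=1}^{N-1}(1-u\zeta^{-j})^{j/N}$, so that $|g(1)|=N^{1/2}$. For $u^N+v^N=1$ define $N$-periodic functions by
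$$\psi_+(k)=\frac{g(u)}{g(1)}\prod_{j=1}^k\frac{v}{1-u\zeta^j},\qquad
\psi_-(k)=\frac{1-u^N}{N(1-u)}\,\frac{g(1)}{g(u)}\prod_{j=1}^k\frac{1-u\zeta^{j-1}}{v}.$$

Let $z$ be an idealizable cocycle on $T$ representing $\rho$. Lift its values to $SL(2,\C)$. The signs in the cocycle relations form a $2$-cocycle $\varphi$, which represents $w_2(\rho)$. Write the upper right entry of the lift of $z(e)$ as $e^{2\pi i\gamma_e}$, and put $(s,t)=\ell(\gamma)$. By the Ptolemy relation, the cross-ratio moduli are
$$w_0=(-1)^{f_0}e^{2\pi is},\qquad w_1=(-1)^{f_1}e^{2\pi it},$$
with $f$ as in (\ref{deff}). The log-branches $l_0=2\pi is$ and $l_1=2\pi it$ form a global flattening. Indeed their signed sums around the edges vanish by Lemma \ref{flow}. The parity condition holds because $\varphi$ telescopes along a normal loop, and such a loop passes an even number of edges of type $02$ or $13$.

As in \cite{BB2}, the flattening fixes the $N$-th roots
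$$u=(-1)^{f_0}\zeta^{s},\qquad v=(-1)^{f_1}\zeta^{-t}.$$
The symmetrized quantum dilogarithm of $\Delta$ \cite[Def. 3.2]{BB1}, \cite[\S 2]{BB2} vanishes on the states $x$ with $x_1\ne x_0+x_2$ mod $N$. On the others it equals $\zeta^{*(x_3x_0+(m+1)x_3^2)}\Psi_\Delta(k(x))$, where
$$\Psi_\Delta(k)=(u^{-c_1}v^{-c_0})^m\ \zeta^{-mc_1k}\ \psi_*(k+m*c_0).$$
The invariant $H_N(W,L,\rho)$ is the state sum of the product of these weights, multiplied by $N^{-n_0}$, where $n_0$ is the number of vertices. Up to $\equiv$ it does not depend on any of the choices \cite[Th. 4.14]{BB1}, \cite{BB2}. This remains true when $T$ is not quasi-regular \cite[\S 4.5]{BB1}.

For a flow mod $N$ we have
$$x_3x_0+(m+1)x_3^2=-x_0k+(m+1)(x_1^2+x_3^2-x_0^2-x_2^2),$$
and the squares cancel between adjacent tetrahedra. Therefore
\begin{equation}\label{ssum}
H_N(W,L,\rho)\equiv N^{-n_0}\sum_kK(k)\prod_\Delta\Psi_\Delta(k_\Delta),\qquad K(k)=\sum_{x:\ k(x)=k}\zeta^{-\langle x_0,k\rangle},
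\end{equation}
where $x$ runs over the flows mod $N$.

\medskip

\noindent{\bf The kernel $K$.} For $\nu=(a,b)$ define a unitary operator on functions of $k$ by
$$(U_\nu K)(k)=\zeta^{\langle k,b\rangle+(m+1)\langle a,b\rangle}K(k+a).$$
It depends only on $\nu$ mod $N$, and $U_\nu U_{\nu'}=\zeta^{\Omega(\nu,\nu')}U_{\nu'}U_\nu$.

\begin{lem}\label{stab}
(i) Let $K'$ be fixed by the $U_\nu$ for all $\nu$ in a primitive Lagrangian sublattice $\Lambda'$. Then $K'(a)=\zeta^{-(m+1)\langle a,b\rangle}K'(0)$ for $(a,b)\in\Lambda'$, and $K'$ vanishes elsewhere.

\noindent (ii) The kernel $K$ is fixed by the $U_\nu$, $\nu\in\bar\Lambda$, and $K(0)$ is moderate.
\end{lem}

\Proof (i) Invariance forces $\langle k,b\rangle=0$ mod $N$ on the support of $K'$, for all $(a,b)\in\Lambda'$ with $a=0$ mod $N$. Since $\Lambda'$ mod $N$ is its own orthogonal, this means that $k$ is the first component of one of its elements. The values follow from $(U_\nu K')(0)=K'(0)$.

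(ii) Replace $x$ by $x+x^\lambda$ in (\ref{ssum}). By Lemma \ref{flow} we get $U_{\ell(\lambda)}K=K$. By Lemma \ref{lagr}, $\bar\Lambda$ and $\Lambda$ agree mod $N$. Finally, $K(0)$ is the number of flows mod $N$ with $k(x)=0$. \cvd

\noindent{\bf Collapsing the thin tetrahedra.} Let $A$ be the lattice of first components of $\Lambda_0$. Since $\Lambda_0$ is Lagrangian, the formula $Q(a,a')=\langle a,b'\rangle$, for $(a',b')\in\Lambda_0$, defines a symmetric integral form on $A$. Write $Q(a)=Q(a,a)$, and put
$$\Ll(w;l_0,l_1)=\Li(w)+l_0\log(1-w)+\tfrac12\,l_0l_1 .$$

\begin{prop}\label{latsum}
Let $L$ be regular and $\rho$ admissible. There is a moderate sequence $\kappa_N$, independent of $\rho$, such that
\begin{equation}\label{thick}
H_N(W,L,\rho)\equiv\kappa_N\sum_{a\in A/NA}\zeta^{-(m+1)Q(a)}\prod_{\Delta\ {\rm thick}}\Psi_\Delta(a_\Delta).
\end{equation}
The parameters $(s,t)$ of the thick tetrahedra form a vector of $\Lambda_0\otimes\C$ that does not depend on $N$. The cocycle $\varphi$ has $r(f)$ even, and can be taken the same for all bundles with the same $w_2$. Moreover
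\begin{equation}\label{Rthick}
{\rm R}(W,\rho)=\sum_{\Delta\ {\rm thick}}*\,\Ll(w_0;l_0,l_1)+{\rm const}\quad{\rm mod}\ \pi^2,
\end{equation}
where the constant depends only on $T$ and $\varphi$.
\end{prop}

\Proof Admissibility assigns points of $\C{\rm P}^1$, equivariantly, to the vertices of the universal cover of $T$. They coincide at the two ends of the edges of $H$, and only there. Move them along generic analytic arcs with parameter $\epsilon$. We get a convergent family of cocycles, idealizable for small $\epsilon\ne0$, which all compute $H_N(W,L,\rho)$. As $\epsilon\to0$, the number $\gamma_e$ converges for $e$ outside $H$, and is $O(\log\epsilon)$ for $e$ in $H$.

The modulus of an edge of $H$ in a thin tetrahedron tends to $1$. So $r(\ell(\gamma))$, which does not involve the edges of $H$, tends to a vector of half-integers. Changing the lifts and the logarithms adds any element of $\frac12\Z^E$ to $\gamma$. By Lemma \ref{jumps} we may thus assume that this limit is $0$, and then $r(f)$ is even. For another bundle with the same $w_2$, choose lifts with the same $\varphi$. The limit is then integral, and only the logarithms need to be changed. In the limit, the thick part of $\ell(\gamma)$ lies in $\Lambda_0\otimes\C$.

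Consider a thin tetrahedron. If its edges in $H$ are among $01$ and $23$, then $c_0=0$, $u\to1$ and $|1-u|=O(|v|^N)$. So $\Psi_\Delta$ tends to the Kronecker function at $k=0$. If its edge in $H$ is $12$, then $c_1=0$, $u\to0$ and $v\to1$. So $\Psi_\Delta$ tends to the constant $1/g(1)$ or $g(1)/N$.

Let $\Psi^0$ be the tensor product of these limits, with the constants replaced by $1$. Let $Y$ be the group of vectors mod $N$ that are supported on the thin tetrahedra and killed by $r$. The $U_\nu$, $\nu\in Y$, fix $\Psi^0$, and their average is the orthogonal projection onto it. Let $K_0$ be the contraction of $K$ with $\Psi^0$, a function of the thick variables. By Lemma \ref{stab} (ii) it is fixed by the $U_\nu$, $\nu\in\Lambda_0$.

The Hermitian product of $K$ and $U_\nu K$ is $\|K\|^2$ if $\nu$ lies in the reduction $\bar\Lambda_N$ of $\bar\Lambda$ mod $N$. Otherwise it is $0$, by the commutation relation. Hence
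$$\|K_0\|^2=\|\Psi^0\|^2\,\|K\|^2\,|Y\cap\bar\Lambda_N|\,/\,|Y|,$$
which is moderate. By Lemmas \ref{red} and \ref{stab} (i), $K_0(0)$ is moderate too, and (\ref{ssum}) becomes (\ref{thick}).

Finally, let $p,q$ be the integers with $l_0=\log w+p\pi i$ and $l_1=-\log(1-w)+q\pi i$. Then $\Ll$ is Neumann's lift of the Rogers dilogarithm plus $\pi^2/6-pq\pi^2/2$. So (\ref{Rthick}) holds for $\epsilon\ne0$ with the sum taken over all tetrahedra \cite{N2,BB2}. The value of $\Ll$ on a thin tetrahedron tends to $\pi^2/6$ or $0$ in the two cases above. \cvd

\section{Asymptotics of the QHI}

\subsection{The main results}\label{STAT}

\begin{teo}\label{exist}
Every link in $W$, possibly empty, is a sublink of a regular link $L$ for which every flat $PSL(2,\C)$-bundle on $W$ is admissible.
\end{teo}

\begin{teo}\label{asym}
Let $L\subset W$ be a regular link and $\rho$ an admissible bundle.

\noindent (1) Assume that (\ref{cond}) holds. Then, for a suitable determination of ${\rm R}(W,\rho)$,
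$$H_N(W,L,\rho)\equiv Z_N\ \exp\Big(\frac{{\rm R}(W,\rho)}{2\pi iN}\Big)\ \big(1+O(e^{-\sigma N})\big).$$
The constant $\sigma>0$ and the sequence $Z_N$ do not depend on $\rho$, and
$$|Z_N|=C_N\,N^D\exp\Big(\frac{N\,\Vol(W\setminus L)}{2\pi}\Big)\big(1+O(1/N)\big),$$
with $D$ constant and $C_N$ positive and periodic in $N$.

\noindent (2) If (\ref{cond}) fails, then $\limsup\,\frac{2\pi}{N}\log|H_N(W,L,\rho)|<\Vol(W\setminus L)$.
\end{teo}

The map $h\mapsto h^3$ is linear, because $h^2h'+hh'^2=Sq^1(hh')=0$. So, by Poincar\'e duality, (\ref{cond}) singles out one class $w_2$ on each $W$.

\subsection{Existence of regular links}\label{EXIST}

We prove Theorem \ref{exist} by lifting a suitable augmented link to a branched cover.

\medskip

\noindent{\bf A family of links in $S^3$.} Consider the annulus $\mathcal{A}=(\R/2p\Z)\times[0,2q+1]$ with its integer grid. In the row $j$, group the points into {\it dominoes} $\{(i,j),(i+1,j)\}$. Here $i$ has the parity of $j$ if $j\le q$, and the other parity if $j>q$. In an unknotted solid torus around $\mathcal{A}\subset S^3$ draw the following curves.
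\begin{itemize}
\item The {\it rails} are the horizontal circles of the grid.
\item The {\it threads} consist of the vertical edges, slightly shortened. At each domino they are joined in pairs by an arc north of the rail and an arc south of it. In the two extreme rows only one arc is present.
\item Each domino has a {\it belt}, a small circle in the vertical plane through its midpoint, perpendicular to the rail, which encloses the rail and these arcs.
\end{itemize}
Next to any belt outside the extreme rows we allow a half twist of either sign, which exchanges the two threads around the rail. Add the core $C$ of the complementary solid torus, and call the resulting link $L_1$.

In the half space model, let $\Pi$ be the region over $\mathcal{A}$ above the hemispheres of radius $1/2$ centred at $\Z^2$ (black) and at $(\Z+\frac12)^2$ (white). It is right-angled, and its ideal vertices are $\infty$ and the midpoints of the edges of the grid.

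Cut $S^3\setminus L_1$ along the projection annulus and the disks bounded by the belts. As for any augmented link \cite{AT,Pu}, we get two copies of $\Pi$. The white faces and the two vertical walls are the regions of the diagram. The two black faces of a domino are the two sides of a half disk. A half twist composes the gluing with a symmetry of the black squares. The vertex $\infty$ lies on $C$, and the midpoints of the vertical edges lie on threads. The midpoint of a horizontal edge lies on a belt if the edge is inside a domino, and on a rail otherwise.

The cone from $\infty$ over a face is half of a regular ideal octahedron, or a quarter along the walls, and these pieces assemble into whole octahedra. Each octahedron has two opposite vertices on $C$ and two on threads. The last two lie on {\it distinct} components, which are rails or belts; take them as the ends of the axis. Order the components of $L_1$ with the rails and belts first, and orient the edges accordingly. This shows that $L_1$ is regular. Moreover, the vertices of each tetrahedron lie on four distinct components, exactly one of which is a thread.

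\medskip

\noindent{\bf The branched cover.} By \cite{Hi,Mo} there is a simple $3$-fold cover $\pi:W\to S^3$ branched over a knot $B$. Put the given link in general position, and present the union of its image and $B$ as the closure of a braid $\beta$. The arcs of $B$ are coloured by three transpositions, and at least two colours occur at each level of $\beta$.

We may assume that two strands of $B$ never cross with the same colour. Indeed, at such a crossing, bring next to it the nearest strand of another colour, passing over the strands in between. Slide this strand between the two crossing strands, over the lower one and under the upper one, and then take it back. All the new crossings of $B$ with itself, as well as the old one, now show three colours.

Next we draw the closure of $\beta$ with threads. Without half twists, one thread runs around $\mathcal{A}$ between any two consecutive rails, except between the rails $q$ and $q+1$, where there is a row of small circles. A half twist away from these two rails makes two neighbouring threads cross. Half twists at two superposed dominoes of the rows $q$ and $q+1$ join the threads on either side by U-turns.

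So, for $p$ and $q$ large, we can draw the closure of $\beta$ in a proper sector of $\mathcal{A}$, with the braid south of the rail $q$ and the closing strands north of the rail $q+1$. We keep its strands at non-adjacent levels, except when two of them cross. We place its crossings in distinct rows. At every other half twist we let its strand pass over the rail. The remaining threads are just extra components of $L_1$. With these choices:
\begin{itemize}
\item $C$ is null-homotopic in $S^3\setminus B$;
\item each rail passes over $B$ at most once, so it is homotopic in $S^3\setminus B$ to a point or a meridian;
\item the disk of each belt meets $B$ at most once, or twice with distinct colours, so its preimage is a union of disks.
\end{itemize}
Hence all the components of the preimages of $C$, the rails and the belts are null-homotopic in $W$.

Put $L=\pi^{-1}(L_1)$. It contains the given link up to isotopy. Its complement covers that of $L_1$, so $L$ is regular. Given $\rho$, choose for each component of $L$ a point of $\C{\rm P}^1$ fixed by its holonomy. On the null-homotopic components the choice is free. Every edge of $T_0$ joins two distinct components, at least one of them null-homotopic. So a generic choice separates the ends of all edges, and $\rho$ is admissible. \cvd

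\subsection{Proof of the asymptotic formula}\label{ASYM}

We prove Theorem \ref{asym}, starting from (\ref{thick}). From now on all tetrahedra are thick. Put $A_\R=A\otimes\R$, and let $\bar A$ be the set of integer vectors of $A_\R$.

Since $r(f)$ is even, $\varepsilon$ descends to $\Lambda_0$, where it is given by the same formula. By Lemmas \ref{lagr}, \ref{cubic} and \ref{red}, {\it condition (\ref{cond}) holds if and only if $\varepsilon$ vanishes on $\Lambda_0$}. Set
$$\tilde s=s+Nf_0/2,\qquad\tilde t=t+Nf_1/2,$$
so that $u=\zeta^{\tilde s}$ and $v=\zeta^{-\tilde t}$.

\medskip

\noindent{\bf Localization.} By Lemma \ref{fadd} (ii), the term of index $a$ in (\ref{thick}) is at most
$$N^{C}\exp\Big(\frac N{2\pi}\sum_\Delta\Cl(\vartheta_\Delta)\Big),\qquad\vartheta_\Delta=2\pi*\Big(\frac{a_\Delta}N+\frac{f_0}2\Big)+\pi c_0 .$$
The indicator function of the polygon dual to an axis gives a vector of $\Lambda_0$ with zero first component. Orthogonality to this vector says that
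\begin{equation}\label{axis}
\sum *\,a_\Delta=0\quad\hbox{around each axis, for all }a\in A_\R .
\end{equation}
Around an axis the $c_0$ add up to $2$, by the proof of Lemma \ref{angles}. The $f_0$ add up to an even number, since $\varepsilon$ vanishes on $\Lambda$. So the four angles $\vartheta_\Delta$ add up to $0$ mod $2\pi$.

The function $\Cl$ attains its maximum only at $\pi/3$. For four angles with sum $0$ mod $2\pi$, the sum of the values of $\Cl$ is maximal only when all equal $\pi/2$. Indeed, at a maximum no angle vanishes, because $\Cl'(0)=+\infty$. Then $\Cl'$ takes the same value at all four, so they agree up to sign. Mixed signs give at most $2\Cl(\pi/3)<4\Cl(\pi/2)$, and equal signs force a multiple of $\pi/2$.

Thus $\sum\Cl(\vartheta_\Delta)\le\Vol(M)$, with equality exactly when $a/N-a^\circ+f_0/2$ is an integer vector. By Lemma \ref{angles}, $a^\circ\in A_\R$. So equality can occur on $A_\R$ only if $f_0\in\bar A$ mod $2$.

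The vectors $(0,b)\in\Lambda_0$ form the annihilator of the primitive lattice $\bar A$. Hence, if $f_0\notin\bar A$ mod $2$, then $\varepsilon$ is nonzero on one of them, and conclusion (2) holds. Otherwise we choose the integer vector $f$ with $f_0\in\bar A$. Up to an error $O(e^{N(\Vol(M)/2\pi-\sigma)})$, we may then keep only the terms with $a/N$ in small neighbourhoods of the points
$$a^\circ-f_0/2+\alpha,\qquad\alpha\in\bar A/A .$$

\noindent{\bf Separating the bundle.} Near such a point write $a=x+N\alpha$ and $y=x+\tilde s$. Then $y\in A\otimes\C$, and $y/N$ is close to $a^\circ$. The function $\Psi_\Delta$ is $N$-periodic, and $(u^{-c_1}v^{-c_0})^m=\zeta^{m(c_0\tilde t-c_1\tilde s)}$. So Lemma \ref{fadd} (i) gives
\begin{equation}\label{local}
\Psi_\Delta(a)\equiv g_*\ e^{*\tilde\Ll/2\pi iN}\ \zeta^{-*\tilde t(x+\tilde s/2)}\ \zeta^{-mc_1y}\,S_*(y+m*c_0),
\end{equation}
where $\tilde\Ll=\Ll(w_0;2\pi i\tilde s,2\pi i\tilde t)$. Note that the symmetrization factor has been absorbed exactly.

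Choose $b'$ with $(f_0,b')\in\Lambda_0\otimes\R$, and put $\eta=f_1-b'$. For $(a,b)\in\Lambda_0$ we have $\langle\eta,a\rangle=-\Omega(f,(a,b))$. Hence $\varepsilon$ is the homomorphism $Q(a)+\langle\eta,a\rangle$ mod $2$ on $A$.

We use three identities. First, since $(s,t)\in\Lambda_0\otimes\C$, we have $\langle\tilde t,\cdot\rangle=Q(\tilde s,\cdot)+\frac N2\langle\eta,\cdot\rangle$ on $A\otimes\C$. Therefore
$$\zeta^{-Q(x)/2-\langle\tilde t,\,x+\tilde s/2\rangle}=\zeta^{-Q(y)/2}\ e^{-i\pi\langle\eta,\,x+\tilde s/2\rangle}.$$
Second, $Q(\alpha,a)$ is an integer, so
$$\zeta^{-(m+1)Q(a)}=(-1)^{Q(a)}\,e^{i\pi NQ(\alpha)}\,\zeta^{-Q(x)/2}.$$
Third, by the definition of $\Ll$, with $l_1=-\log(1-w_0)+q\pi i$,
$$\tilde\Ll-\Ll=\frac{i\pi N}2(f_1l_0-f_0l_1)-\pi^2Nf_0q-\frac{\pi^2N^2}2f_0f_1 .$$
Here $q=f_1$ mod $2$, and $\langle f_1,s\rangle-\langle f_0,t\rangle=\langle\eta,s\rangle$. So, up to a sign and a factor of modulus one independent of $\rho$,
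$$\prod_\Delta e^{*\tilde\Ll/2\pi iN}=e^{i\pi\langle\eta,s\rangle/2}\prod_\Delta e^{*\Ll/2\pi iN}.$$
The factor $e^{i\pi\langle\eta,s\rangle/2}$ cancels against the one in the first identity.

Putting these together with (\ref{Rthick}), the term of index $a$ in (\ref{thick}) is, up to $\equiv$,
\begin{equation}\label{term}
B_N\ \exp\Big(\frac{{\rm R}(W,\rho)}{2\pi iN}\Big)\ \chi(\alpha)\ (-1)^{\varepsilon(a)}\ G_N(y).
\end{equation}
Here $B_N$ is moderate, $\chi(\alpha)=e^{i\pi N(Q(\alpha)+\langle\eta,\alpha\rangle)}$, and
$$G_N(y)=\zeta^{-Q(y)/2}\prod_\Delta\zeta^{-mc_1y_\Delta}\,S_*(y_\Delta+m*c_0).$$
For a fixed $w_2$, none of $B_N$, $\chi$, $G_N$ depends on $\rho$. The bundle only determines the translate of $A$ over which $y$ runs.

\medskip

\noindent{\bf The stationary point.} By Lemma \ref{fadd} (iii), on a complex neighbourhood of $a^\circ$ in $A\otimes\C$ we have $G_N(N\xi)=e^{N\Phi(\xi)}(G_0(\xi)+O(1/N))$. The holomorphic function $G_0$ has no zero, and
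$$\Phi(\xi)=-i\pi Q(\xi)-i\pi\sum_\Delta c_1\xi_\Delta+\frac1{2\pi i}\sum_\Delta*\,\Li\big(e^{2\pi i(\xi_\Delta+*c_0/2)}\big).$$
At $\xi=a^\circ$ the argument of $\Li$ is $e^{i*\theta_0}$. By Lemma \ref{angles}, $dQ=2\langle b^\circ,d\xi\rangle$ there. Hence
$$d\Phi(a^\circ)=\sum_\Delta\Big(-i(\theta_1-\pi c_1)-i\pi c_1-*\log(1-e^{i*\theta_0})\Big)d\xi_\Delta .$$
Since $\theta_1=(\pi-\theta_0)/2$, the imaginary parts of the coefficients cancel. What remains is $-\log\sqrt2$ times $\sum*\,d\xi_\Delta$, summed over the tetrahedra lying in octahedra. This vanishes by (\ref{axis}).

So $a^\circ$ is a critical point, and ${\rm Re}\,\Phi(a^\circ)=\Vol(M)/2\pi$. The Hessian of ${\rm Re}\,\Phi$ on $A_\R$ is negative definite, because $\Cl''<0$ on $(0,\pi)$.

Now apply Lemma \ref{poisson} for each $\alpha$. If $\varepsilon\ne0$, all these sums are exponentially smaller than $e^{N\Vol(M)/2\pi}$, which completes the proof of (2). If $\varepsilon=0$, the sum of the $G_N(y)$ equals, up to such an error, a number $I_N$ that depends neither on $\alpha$ nor on $\rho$: the integral of $G_N$ over a real box, divided by the covolume of $A$. By Laplace's method,
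$$|I_N|={\rm const}\cdot N^{d/2}e^{N\Vol(M)/2\pi}(1+O(1/N)),$$
with a nonzero constant and $d$ the rank of $A$. Thus (1) holds with
$$Z_N=\kappa_NB_N\Gamma_NI_N,\qquad\Gamma_N=\sum_{\alpha\in\bar A/A}\chi(\alpha),$$
provided that $\Gamma_N$ is moderate.

\medskip

\noindent{\bf The Gauss sum.} As $\varepsilon=0$, the function $\chi$ is well defined on $\bar A/A$. The pairing $Q$ mod $\Z$ on this group is non-degenerate. Indeed, suppose $Q(\alpha,\bar A)\subset\Z$, and take $(\alpha,b)\in\Lambda_0\otimes\R$. The form $\langle b,\cdot\rangle$ is integral on the primitive lattice $\bar A$. So we can make $b$ integral by adding a vector that annihilates $A$. Since $\Lambda_0$ is primitive and Lagrangian, it follows that $\alpha\in A$.

We have $\chi(\alpha+\alpha')=\chi(\alpha)\chi(\alpha')e^{2\pi iNQ(\alpha,\alpha')}$. Therefore $|\Gamma_N|^2$ is $|\bar A/A|$ times the sum of $\chi$ over the $N$-torsion subgroup. On that subgroup $\chi$ is a character, and its square is trivial because $N\alpha\in A$. As $N$ is odd, $\chi$ itself is trivial there. So $|\Gamma_N|$ is positive and periodic in $N$, and the proof is complete. \cvd

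\subsection{Complements}\label{COMP}

\begin{cor}\label{volume}
Assume that $h^3=0$ for all $h\in H^1(W;\Z/2)$, and let $L$ be as in Theorem \ref{exist}. Then every bundle $\rho$ that lifts to $SL(2,\C)$ satisfies (\ref{ratio}), and
$$\Vol(\rho)=\lim_{N\to\infty}2\pi N\log\left|\frac{H_N(W,L,\rho)}{H_N(W,L,\rho_0)}\right| .$$
Both limits converge exponentially fast. If $W$ is hyperbolic and $\rho$ is its holonomy, the last limit is the hyperbolic volume of $W$.
\end{cor}

\Proof Apply Theorem \ref{asym} to $\rho$ and $\rho_0$, and use ${\rm R}(W,\rho_0)=0$. Hyperbolic holonomies lift to $SL(2,\C)$. \cvd

The hypothesis holds when $H_1(W;\Z)$ has no direct summand $\Z/2$, since then $h^2=0$ for all $h$. In particular it holds for homology spheres.

It also holds for some finite cover of {\it every} closed hyperbolic $3$-manifold. By Agol's theorem \cite{Ag} some finite cover fibres over the circle. After a further cyclic cover the monodromy acts trivially on the mod $4$ homology of the fibre, and then $H_1$ has no summand $\Z/2$. So the QHI of that cover determine the volume of $W$.

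\begin{exa}{\rm
Let $W$ be the $p/q$ surgery on the figure-eight knot, $L$ the core of the surgery, and $\rho$ the hyperbolic holonomy of $W$. The link $L$ is regular. By Thurston's Dehn filling theorem, $\rho$ is defined and admissible for all but finitely many slopes. The cubic form of $W$ is nonzero exactly when $p=2$ mod $4$. Therefore
$$\lim_{N\to\infty}\frac{2\pi}N\log|H_N(W,L,\rho)|=\Vol(S^3\setminus 4_1)$$
if $p\ne2$ mod $4$, while the growth rate is strictly smaller if $p=2$ mod $4$. So even for a geodesic in a closed hyperbolic manifold, with the hyperbolic holonomy, the Volume Conjecture needs the hypothesis (\ref{cond}).}
\end{exa}

\section{On the Volume Conjecture}\label{CONJ}

Theorem \ref{asym} suggests the following form of the Volume Conjecture for closed triples.

\begin{conj}\label{general}
The conclusions of Theorem \ref{asym} hold for every hyperbolic link $L$ in $W$ and every flat $PSL(2,\C)$-bundle $\rho$.
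\end{conj}

We have {\it not} proved this. For $W=S^3$ it contains Kashaev's conjecture for odd $N$, by \cite{BB4}.

Section \ref{SUMS}, and the separation of the bundle in (\ref{term}), apply to any branched ideal triangulation of $W\setminus L$ and any admissible bundle. Regularity is what places the complete hyperbolic structure on the real summation torus, at the maximum of the modulus of the summand. For a general link it is a complex critical point, and one must show that no other part of the sum dominates it. We do not know how to do this.

\section{Appendix: quantum dilogarithms}

\noindent{\bf Faddeev's function.} For $-1<{\rm Re}\,s<N$ put
$$\log S(s)=\int_{\R+i0}\frac{e^{(2s+1-N)x}}{4x\,\sinh x\,\sinh Nx}\,dx .$$
This is Faddeev's quantum dilogarithm \cite{Fa}. A residue computation gives $S(s+1)=S(s)/(1-\zeta^{s+1})$. So $S$ extends to a meromorphic function, with zeros and poles only at integers. Put
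$$S_+(s)=S(s),\quad S_-(s)=1/S(s+N-1),\qquad g_+=1/g(1),\quad g_-=g(1)/N .$$
Part (i) of the next lemma is a form of an identity of Garoufalidis and Kashaev \cite{GK}.

\begin{lem}\label{fadd}
Let $u=\zeta^s$ and $v=\zeta^{-t}$, with $w=e^{2\pi is}=1-e^{-2\pi it}$.

\noindent (i) For all $k\in\Z$, with $\Ll=\Ll(w;2\pi is,2\pi it)$,
$$\psi_*(k)\equiv g_*\ e^{*\Ll/2\pi iN}\ \zeta^{-*t(k+s/2)}\ S_*(k+s).$$

\noindent (ii) For fixed $w$ there is a constant $C$ such that
$$|\psi_*(k)|\le N^C\exp\Big(\frac N{2\pi}\Cl\Big(\frac{2\pi*(k+{\rm Re}\,s)}N\Big)\Big).$$

\noindent (iii) For fixed $k$, uniformly for $\xi$ in compact subsets of $0<{\rm Re}\,\xi<1$,
$$S(N\xi+k)=\exp\Big(\frac N{2\pi i}\Li(e^{2\pi i\xi})\Big)(1-e^{2\pi i\xi})^{-k-1/2}\big(1+O(1/N)\big).$$
\end{lem}

\Proof (i) Let ${\rm Im}\,s>0$, and set $\Sigma=\sum_{N\nmid j}u^j/(j(1-\zeta^{-j}))$. Expanding the logarithms gives
$$\log g(u)=\Sigma+\frac mN\log(1-w).$$
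Now close the contour that defines $S$ in the upper half plane. The simple poles $i\pi j/N$, $N\nmid j$, and the double poles $i\pi j$ give
$$\log S(s)=\Sigma-\frac{2s+1-N}{2N}\log(1-w)-\frac{\Li(w)}{2\pi iN}.$$
Hence $g(u)=S(s)\exp\big((\Li(w)+2\pi is\log(1-w))/2\pi iN\big)$. The product in $\psi_+(k)$ equals $\zeta^{-tk}S(k+s)/S(s)$, and the formula for $\psi_+$ follows.

In the same way the product in $\psi_-(k)$ equals $\zeta^{tk}(1-u)S(s)/S(k+s-1)$. Use $1-u^N=e^{-2\pi it}$ and replace $k$ by $k+N$ to get the formula for $\psi_-$.

The function $\Ll$ is analytic in $(s,t)$ modulo $4\pi^2$. So the $N$-th powers of both sides are analytic on the connected curve of pairs $(s,t)$, and the restriction on $s$ can be dropped.

(ii) By (i), replacing $s$ by $s+1$ amounts to replacing $k$ by $k+1$. So we may assume $|{\rm Re}\,s|\le1$. Comparing sums with integrals, we get for $0\le k<N$
$$\sum_{j=1}^k\log|1-\zeta^{s+j}|=-\frac N{2\pi}\Cl(2\pi k/N)+O(\log N),$$
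and $\log|g(u)|=N\int_0^1x\log(2\sin\pi x)\,dx+O(\log N)=O(\log N)$. The bound follows.

(iii) This is the classical expansion. It is obtained by rescaling $x$ to $x/N$ and expanding the integrand in $1/N$. \cvd

\noindent{\bf Sums over translated lattices.} The last lemma is a standard form of Poisson summation.

\begin{lem}\label{poisson}
Let $A\subset\R^d$ be a lattice and $\varepsilon:A\to\Z/2$ a homomorphism. Let $\Phi$ be holomorphic near $\xi_0\in\R^d$, with $d\Phi(\xi_0)=0$ and with the Hessian of ${\rm Re}\,\Phi$ negative definite on $\R^d$. Let $G_N$ be holomorphic, with $G_N(N\xi)=O(|e^{N\Phi(\xi)}|)$ near $\xi_0$.

Then for a small box $U$ centred at $\xi_0$ there is $\sigma>0$ with the following property. For $y_0\in\C^d$ with bounded imaginary part, the sum of $(-1)^{\varepsilon(a)}G_N(y_0+a)$ over the $a\in A$ with ${\rm Re}(y_0+a)\in NU$ equals
$$\frac{\delta_{\varepsilon,0}}{{\rm covol}(A)}\int_{NU}G_N(y)\,dy+O\big(e^{N({\rm Re}\,\Phi(\xi_0)-\sigma)}\big).$$
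\end{lem}

\Proof Take coordinates in which $A=\Z^d$ and $U$ is a cube. Write $(-1)^{\varepsilon(a)}=e^{i\pi\,n\cdot a}$ with $n\in\{0,1\}^d$. Near $\xi_0$ we have
$${\rm Re}\,\Phi(\xi_0+p+ip')\le{\rm Re}\,\Phi(\xi_0)-C_1|p|^2+C_2|p'|^2 ,$$
with $C_1>0$. So we may move the faces of the box by bounded amounts, and place them midway between lattice points.

For an interval $I$ with half-integer ends, the residue theorem gives
$$\sum_{a\in I\cap\Z}F(a)=\int_IF\,da+\sum_\pm\int_{I_\pm}F\,\frac{e^{\pm2\pi ia}}{1-e^{\pm2\pi ia}}\,da .$$
Here $I_\pm$ consists of the three other sides of the rectangle over $I$ of height $\pm\kappa N$. Apply this in each variable, with $\kappa$ small.

A variable that runs over $I_\pm$ contributes a factor $O(e^{-\pi|{\rm Im}\,a|/2})$, even after taking into account $e^{i\pi\,n\cdot a}$ and $C_2|p'|^2$. Either it lies on the horizontal side, where $|{\rm Im}\,a|=\kappa N$, or it lies on a vertical side, where $|p|$ is bounded below. So every term in which some variable runs over $I_\pm$ goes into the error.

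It remains the integral over the box. If $n_j=1$ for some $j$, deform the $j$-th path to $I_+$; the same estimate applies. If $n=0$, Cauchy's theorem removes the imaginary part of $y_0$, up to the same error. \cvd

\end{document}
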